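\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^n}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ho}{H^{\circ}}
\newcommand{\oX}{\overline{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{A Uniform Volume Gap for Alexandrov Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an Alexandrov space with curvature at least $-1$, or more generally a noncollapsed $\mathrm{RCD}(-(n-1),n)$ space, with a map of degree $d\neq0$ to a closed hyperbolic $n$-manifold $M$. For $n\ge 8$ we prove that either the map is homotopic to an almost isometric covering, or $\Vol(X)\ge |d|\Vol(M)+\varepsilon$, where $\varepsilon>0$ depends only on $n$ and the accuracy asked for. No bound on diameter, volume, injectivity radius or degree is assumed. For $3\le n\le 7$ we obtain a gap of the size of a power of the systole of $M$. The order of the gap is optimal for $n=3$ and for $n\ge8$.
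\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $M$ be a closed oriented hyperbolic manifold of dimension $n\ge3$. Storm \cite{St1} proved that $\Vol(X)\ge\Vol(M)$ for every Alexandrov space $X$ with curvature at least $-1$ which is bilipschitz to $M$. We show that in high dimensions this inequality has a gap which is the same for all $M$. Below, a \emph{space} is a noncollapsed $\mathrm{RCD}(-(n-1),n)$ space. This includes $n$-dimensional Alexandrov spaces with curvature at least $-1$, and Riemannian manifolds with $\mathrm{Ric}\ge-(n-1)$.

\medskip
\noindent\textbf{Theorem \ref{main}, for $n\ge8$.} \emph{For each $\delta>0$ there is $\varepsilon=\varepsilon(n,\delta)>0$ with the following property. Let $X$ be a compact oriented space and $f:X\to M$ a map of degree $d\ne0$. If
$$\Vol(X)\le|d|\Vol(M)+\varepsilon,$$
then $f$ is homotopic to a covering map whose lift to the universal covers is a $\delta$-isometry on every ball of radius $1/\delta$. If $X$ is a Riemannian manifold, the covering is a local diffeomorphism.}
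\medskip

In the remaining dimensions the same holds with $\varepsilon\min\{1,\sys M\}^\alpha$ in place of $\varepsilon$, where $\sys M$ is the length of a shortest closed geodesic and $\alpha$ is as follows.
$$\begin{array}{c|ccccc}
n&3&4&5&6,\,7&\ge8\\ \hline
\alpha&1&>1/2&>1/3&>0&0
\end{array}$$
In dimension $3$ the exponent cannot be lowered. In no dimension can $\varepsilon$ be replaced by a function of $\Vol(M)$ tending to infinity (Proposition \ref{sharp}). We do not know whether $\alpha=0$ is allowed for $4\le n\le7$. Section \ref{conclusion} explains the difficulty.

Here are two consequences.

\medskip
\noindent\textbf{Corollary \ref{cone}.} \emph{Let $n\ge8$, and let $X$ be a cone-manifold bilipschitz to $M$, with curvature at least $-1$ and cone angles at most $2\pi$. If some cone angle is at most $\vartheta<2\pi$, then $\Vol(X)\ge\Vol(M)+\varepsilon(n,\vartheta)$.}

\medskip
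\noindent\textbf{Corollary \ref{smooth}.} \emph{Let $n\ge8$, and let $X$ be a closed Riemannian manifold with $\mathrm{Ric}\ge-(n-1)$ and a degree one map to $M$. Either $X$ is diffeomorphic to $M$, or $\Vol(X)\ge\Vol(M)+\varepsilon(n)$.}
\medskip

For manifolds, the inequality $\Vol(X)\ge|d|\Vol(M)$ and its equality case are due to Besson--Courtois--Gallot \cite{BCG}. Storm treated the equality case for singular spaces in \cite{St2}. Bessi\`eres--Besson--Courtois--Gallot \cite{BBCG} proved Corollary \ref{smooth} for all $n\ge3$, but with a gap depending on the diameter of $M$. They also observed that a gap proportional to $\Vol(M)$ must depend on the size of $M$. The closest result to ours is that of Connell--Dai--N\'u\~nez-Zimbr\'on--Perales--Su\'arez-Serrato--Wei \cite{C+}. They prove the inequality, rigidity and stability for RCD spaces, and allow more general targets. Their stability theorem needs a diameter bound, and has the index of $f_*\pi_1(X)$ in place of the degree. Stability theorems for volume entropy appear in \cite{CRX}, under a diameter bound, and in \cite{So}, for a fixed $M$.

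A diameter bound leaves only finitely many $M$, and it prevents collapse. Without one, $M$ has arbitrarily thin Margulis tubes, and it may appear that the topology could be changed deep inside such a tube at almost no cost in volume. In dimension $3$ this does happen. The main work of this paper is to exclude it for $n\ge8$.

\subsection{Sketch of proof}
We build a barycenter map $F$, as in \cite{BCG}, from a harmonic family of measures at infinity. It satisfies $|\Jac F|\le1$, and the integral of $\rho=1-\Jac F$ is the volume excess $D$. We show that the $L^1$ norm of the tension field of $F$, away from a small set, is also $O(D)$. It is important that this bound is linear in $D$.

Where $\rho$ is small on average, $F$ is almost an isometry. This handles the thick part. Deep in a tube the average of $\rho$ need not be small, so we look at a large sphere, of radius $s$, about a point $p$ of the tube. If $\rho$ has integral much less than $e^{(n-3)s}$ near this sphere, the distance from $p$ yields a subsolution of the Yamabe equation on $S^{n-1}$. Bishop's inequality and the sharp Sobolev inequality force this subsolution to be standard, and then $F$ is almost an isometry near $p$. On the other hand, we can choose $s$ so that the relevant region covers $X$ with multiplicity about $e^{\lceil n/2\rceil s}$. Finally, $\lceil n/2\rceil<n-3$ exactly when $n\ge8$.

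Two of these ideas are borrowed. Harmonic families of measures go back to Garnett \cite{Ga}, and using them with a sharp Harnack inequality follows Thurston's approach to the Milnor--Wood inequality (see \cite{AMN}). Playing volume comparison against the Yamabe inequality at infinity is due to Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}, for asymptotically hyperbolic manifolds.

\section{Preliminaries}

Put $N=n-1$ and $S=\partial\HH$. Let $V(r)$ be the volume of a ball of radius $r$ in $\HH$, let $B_\theta$ be the Busemann function of $\theta\in S$, and let $\nu_z$ be the visual probability measure of $z\in\HH$. Constants depend only on $n$ unless stated otherwise. A map $F:\overline B(x,R)\to\HH$ is a \emph{$\delta$-isometry} if it changes distances by less than $\delta$ and its image is at Hausdorff distance less than $\delta$ from $\overline B(F(x),R)$.

\subsection{Spaces}
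Volume is $n$-dimensional Hausdorff measure. That Alexandrov spaces are spaces in our sense follows from \cite{Pe}. We use the following standard facts \cite{AGS,DG2,Gi,vR}. A space is rectifiable, with Euclidean tangent spaces almost everywhere. The Bishop, Bishop--Gromov and segment inequalities hold. The heat semigroup $P_t$ preserves constants, has a positive kernel, and sends bounded functions to Lipschitz functions with uniform bounds. For $r=d(p,\cdot)$ we have $|\nabla r|=1$ a.e., and
\begin{equation}\label{lap}
\int\nabla g\cdot\nabla r\ge-N\int g\coth r
\end{equation}
for Lipschitz $g\ge0$ with compact support away from $p$. We also need two deeper results.

\begin{thm}[{\cite[Theorem 1.6]{ZZ}}]\label{yau}
A positive harmonic function $u$ on a space satisfies $|\nabla u|\le Nu$.
\end{thm}

\begin{thm}[\cite{CJN,BNS,HP}]\label{reif}
For every $L$ there are $r_0,\delta_0>0$ with the following property. Let $F:\overline B(x,1)\to\HH$ be an $L$-Lipschitz $\delta_0$-isometry whose Laplacian (tension field) is bounded by $L$. Then $F$ maps $B(x,r_0)$ homeomorphically, with uniform bi-H\"older bounds, onto an open set containing $B(F(x),r_0/2)$. If the space and the map are smooth, this restriction is a diffeomorphism.
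\end{thm}

This is the canonical Reifenberg theorem, applied at scale $r_0$ in normal coordinates. The version for maps with bounded Laplacian is due to Honda--Peng; see also \cite[Theorem 3.8]{HZ}.

\begin{lem}\label{limit}
Let $(X_\infty,p)$ be a pointed Gromov--Hausdorff limit of spaces. Suppose $F:X_\infty\to\HH$ is $1$-Lipschitz and maps $\overline B(p,R)$ onto $\overline B(F(p),R)$ for every $R$. Then $F$ is an isometry.
\end{lem}
\begin{proof}
We have $\Vol\overline B(p,R)\ge V(R)$. So $X_\infty$ is noncollapsed and attains equality in Bishop's inequality, and it is isometric to $\HH$ \cite{DG1,DG2}. A $1$-Lipschitz surjection between isometric compact metric spaces is an isometry.
\end{proof}

\begin{lem}\label{mean}
Let $u\ge0$ be a bounded harmonic function on a space, and $r=d(p,\cdot)$. Let $w\in C_c(0,\infty)$ be nonnegative with integral $1$. Then
$$\int \frac{u\,w(r)}{V'(r)}\le u(p),\qquad \int_{r>1}\frac{|\nabla u|^2}{V'(r)}\le C\sup u^2 .$$
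\end{lem}
\begin{proof}
Let $w_0$ be another such weight, supported very near $0$. Define $g\ge0$ with bounded support by $V'(r)g'(r)=\int_0^r(w-w_0)\le0$. For locally Lipschitz $h\ge0$, (\ref{lap}) gives
$$-\int\nabla h\cdot\nabla g(r)\ge\int h\,(w-w_0)(r)/V'(r).$$
By Bishop--Gromov, $\int w_0(r)/V'(r)\le1$. Taking $h=u$ and shrinking the support of $w_0$ proves the first inequality. Taking $h=\sup u^2-u^2$ gives $2\int g|\nabla u|^2\le\sup u^2$. As the support of $w$ goes to infinity, $g(r)$ tends to $\int_r^\infty1/V'\ge c/V'(r)$ for $r>1$.
\end{proof}

\subsection{Orientation}
A space is \emph{oriented} if it carries a metric $n$-current $[X]$ without boundary whose mass measure is the volume \cite{AK}. For spaces without boundary this is equivalent to orientability of the manifold part \cite{BBP}. A locally Lipschitz map $F$ to an oriented $n$-manifold then has a signed Jacobian, and
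\begin{equation}\label{stokes}
\int g\,(\dv Y)\circ F\,\Jac F=-\int\nabla g\cdot\adj(dF)\,Y
\end{equation}
for Lipschitz $g$ and smooth vector fields $Y$ on the target, provided $g\,Y\circ F$ has compact support. Here $\adj$ is the adjugate. The \emph{degree} of $f:X\to M$ is defined by $\int_X\Jac F=d\Vol(M)$, for any Lipschitz $F$ homotopic to $f$. If $X$ is bilipschitz to a Riemannian manifold, these are the usual notions.

\subsection{Margulis tubes}
Write $M=\HH/\Gamma$. Fix $\varepsilon_0\le1$ smaller than a third of the Margulis constant, and put
$$m(z)=\sum_{\gamma\in\Gamma}\bigl(1-d(z,\gamma z)/\varepsilon_0\bigr)_+\ \ge1,\qquad k=\lceil n/2\rceil .$$
The image of $\{m=1\}$ in $M$ has volume at least $c(n)>0$. The components of $\{m>1\}$ are called \emph{tubes}. A tube $\cT$ contains the axis of a maximal cyclic subgroup $\Lambda$. It is precisely invariant under $\Lambda$, and only $\Lambda$ contributes to $m$ on $\cT$. An \emph{outward ray} is a geodesic ray leaving the axis orthogonally. Along it, $m$ decreases strictly until it equals $1$.

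For $y\in\cT$, let $\omega^\pm$ be the directions from $y$ to the two ends of the axis. For $0<\lambda<\pi/4$, let $\cC_\lambda(y)$ be the set of points whose direction from $y$ makes an angle greater than $\lambda$ with both $\omega^+$ and $\omega^-$. The following elementary lemma is proved in the appendix.

\begin{lem}\label{tube}
\begin{enumerate}
\item[(a)] At most $C(L)m(z)$ elements of $\Gamma$ move $z$ by at most $L$. Also $m\le C/\min\{1,\sys M\}$.
\item[(b)] There is $C_1\ge2$ such that if $m(y)\ge C_1e^{kR}$ and $R>0$, then $B(y,R)$ lies in a tube.
\item[(c)] If $\gamma\in\Lambda$ and $z,\gamma z\in\cC_\lambda(y)$, then $d(y,\gamma y)\le C(\lambda)$.
\item[(d)] If $m(y)\ge2$, $z\in\cC_\lambda(y)\cap\cT$ and $d(y,z)\ge C(\lambda)$, then $m(z)<m(y)$.
\end{enumerate}
\end{lem}

\section{Harmonic Barycenters}

Let $X$ be a compact oriented space and $f:X\to M$ a map of degree $d$, which we may take to be positive. The subgroup $f_*\pi_1(X)$ has finite index. We replace $M$ by the corresponding cover. This does not decrease the systole, and does not change
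$$D=\Vol(X)-d\Vol(M).$$
Let $\oX\to X$ be the pullback of $\HH\to M$. It is a connected space with deck group $\Gamma$, and $f$ lifts to an equivariant map $\bar f:\oX\to\HH$.

\begin{lem}
There is a $\Gamma$-equivariant family $(\mu_x)_{x\in\oX}$ of probability measures on $S$, without atoms, such that $x\mapsto\mu_x(\psi)$ is harmonic for every $\psi\in C(S)$.
\end{lem}
\begin{proof}
The functions $\frac1j\int_1^{j+1}P_t[\nu_{\bar f(\cdot)}(\psi)]\,dt$ are uniformly bounded and uniformly Lipschitz. Along a subsequence they converge for all $\psi$, and the limits are $P_t$-invariant. They define an equivariant harmonic family.

By Theorem \ref{yau}, $\mu_x\le e^{Nd(x,x')}\mu_{x'}$. So $u(x)=\max_\theta\mu_x\{\theta\}$ is continuous. It is $\Gamma$-invariant and $u\le P_tu$, so it is constant. Suppose it is positive. If $\mu_x\{\theta\}=u$ for one $x$, then this holds for all $x$ by the maximum principle. Such $\theta$ form a finite nonempty $\Gamma$-invariant subset of $S$, which is impossible.
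\end{proof}

Let $F(x)$ be the barycenter of $\mu_x$, that is, the unique minimum point of $\int B_\theta\,d\mu_x(\theta)$. The map $F:\oX\to\HH$ is equivariant, so it descends to a map homotopic to $f$. Write $\E$ for integration against $\mu_x$, and put
$$v=\nabla B_\theta(F(x)),\qquad H=\E[v\otimes v],\qquad \Ho=H-I/n,\qquad A=dF .$$
Then $\E[v]=0$, and $I-H$ is positive definite.

Fix $o\in\oX$ and write $\mu_x=h_x\mu_o$. The map $x\mapsto h_x\in L^2(\mu_o)$ is locally Lipschitz and has harmonic coordinates. By Theorem \ref{yau}, for a.e.\ $x$,
$$\nabla h=-Nh\,\xi,\qquad|\xi|\le1,\qquad\E[\xi]=0 .$$
By the implicit function theorem, $F$ and $H$ are smooth functions of $h_x$. The chain rules for $\nabla$ and $\Delta$ therefore apply to them: use finitely many coordinates $h^j$ and pass to the limit, noting that $\sum_j|\nabla h^j|^2$ is locally bounded. In particular $F$ is Lipschitz and has a bounded tension field $\tau$. It is smooth if $X$ is.

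\begin{prop}\label{jac}
We have $|\Jac F|\le1$. The function $\rho=1-\Jac F$ satisfies $\int_X\rho=D$ and $|\Ho|^2\le C\rho$. At a.e.\ point where $|\Ho|<1/10$ there is an orientation preserving linear isometry $U$ such that
\begin{equation}\label{close}
|A-U|^2+\bigl||A|^2-n\bigr|+\E\bigl[1-|\xi|^2\bigr]+\E|v-U\xi|^2\le C\rho .
\end{equation}
\end{prop}
\begin{proof}
We have $\nabla_ev=e-(v\cdot e)v$. Differentiating $\E[v]=0$ gives $(I-H)A=NW$, where $W=\E[v\otimes\xi]$. By Cauchy--Schwarz, $(\det W)^2\le\det H\cdot\det\E[\xi\otimes\xi]\le n^{-n}\det H$. For $n\ge3$, \cite[Appendix B]{BCG} gives
$$\frac{(\det H)^{1/2}}{\det(I-H)}\le\Bigl(\frac{\sqrt n}{N}\Bigr)^n\bigl(1-c|\Ho|^2\bigr).$$
The first three assertions follow.

Where $|\Ho|<1/10$, $A$ is bounded, so in proving (\ref{close}) we may assume $\rho$ is small. Since $\Ho$ has trace zero, $\det(I-H)=(N/n)^n(1+O(\rho))$. Thus $\det W\ge n^{-n}(1-C\rho)$. Let $U$ be the orthogonal factor in the polar decomposition of $W$. Then
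$$1-\tfrac12\E[1-|\xi|^2]-\tfrac12\E|v-U\xi|^2=\operatorname{tr}(U^TW)\ge n(\det W)^{1/n}\ge1-C\rho .$$
It follows that $W=HU+O(\sqrt\rho)$, and so $A=U+O(\sqrt\rho)$. Finally, expanding $\det(A^TA)=(1-\rho)^2$ about the identity gives $|A|^2-n=O(\rho)$.
\end{proof}

\begin{prop}\label{tension}
Where $|\Ho|<1/10$, the quantities $|A|$, $|\tau|$ and $|\nabla H|$ are bounded by $C$. Moreover the function $\hat\rho=\rho+|\tau|\mathbf 1_{\{|\Ho|\le1/20\}}$ satisfies $\int_X\hat\rho\le CD$.
\end{prop}
\begin{proof}
We work where $|\Ho|<1/10$. Put $T=\E[v\otimes v\otimes v]$. We have
$$\nabla^2_{e,e}v=-|e|^2v+2(v\cdot e)^2v-(v\cdot e)e .$$
Apply the Laplacian to $\E[v]=0$, using $\Delta h=0$ and $\E[v]=\E[\xi]=0$. This gives
$$(I-H)\tau=-2\,\E\bigl[(|A^Tv|^2+N\,A^Tv\cdot\xi)\,v\bigr].$$
Substitute $2A^Tv\cdot\xi=|A^Tv|^2+|\xi|^2-|A^Tv-\xi|^2$. By (\ref{close}) and $\E[v]=0$, the right side is $-(N+2)\E[(|A^Tv|^2-1)v]+O(\rho)$. Hence
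\begin{equation}\label{tau}
|\tau|\le C(\sqrt\rho\,|T|+\rho).
\end{equation}

It remains to bound $T$ in $L^2$. For a unit vector $e$,
$$\nabla_eH=-2\E[(v\cdot Ae)\,v\otimes v]-N\E[(\xi\cdot e)\,v\otimes v]=-(N+2)T(Ue,\cdot,\cdot)+O(\sqrt\rho).$$
Next, for an orthonormal basis $e_j$,
$$\Delta H=\E\Bigl[\nabla_\tau(v\otimes v)+\sum_j\nabla^2_{Ae_j,Ae_j}(v\otimes v)-2N\nabla_{A\xi}(v\otimes v)\Bigr].$$
The first term is $O(\sqrt\rho)$ by (\ref{tau}). So is the third, by (\ref{close}) and $\nabla_vv=0$. The second is $\E[2I-2n\,v\otimes v]+O(\sqrt\rho)=-2n\Ho+O(\sqrt\rho)=O(\sqrt\rho)$. Therefore
$$\Delta|\Ho|^2=2|\nabla H|^2+2\Ho\cdot\Delta H\ge c|T|^2-C\rho .$$
Integrate this over $X$ against a cutoff $\zeta$ which is a function of $|\Ho|^2$, equals $1$ where $|\Ho|\le1/20$, and is supported where $|\Ho|<1/10$. The gradient of $\zeta$ is bounded, and vanishes unless $\rho\ge c$. Thus $\int_X\zeta|T|^2\le CD$, and (\ref{tau}) finishes the proof.
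\end{proof}

\section{The Analysis}

Call $x\in\oX$ \emph{$\delta$-regular} if, on $\overline B(x,1/\delta)$, we have $|\Ho|<\delta$ and $F$ is a $\delta$-isometry. This is an open condition. We always take $\delta$ so small that, by Proposition \ref{tension}, Theorem \ref{reif} applies at every point in the closure of the $\delta$-regular set. For a path in this closure, subdivision into unit pieces gives two estimates. If the path has length $L$, the images of its endpoints are at distance at most $(1+\delta)L+\delta$. If its image has length $L$, its endpoints are at distance at most $(1+\delta)L+\delta$.

We consider sequences of maps $X_i\to M_i$ as above, and often omit the index. Points $p_i\in\oX_i$ are \emph{asymptotically regular} if, for each $\delta$, $p_i$ is $\delta$-regular for large $i$. We give two criteria for this. The first is local.

\begin{prop}\label{local}
If the average of $\rho$ over $B(p_i,R)$ tends to $0$ for every $R$, then the $p_i$ are asymptotically regular.
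\end{prop}
\begin{proof}
The function $\min\{|\Ho|,1/10\}$ is $C$-Lipschitz and its averages tend to $0$. So $\Ho\to0$ uniformly on each $B(p_i,R)$. By (\ref{close}) and the segment inequality, a subsequence of the $F_i$ converges to a $1$-Lipschitz map $F_\infty:(X_\infty,p)\to\HH$.

Fix $R,\epsilon>0$. For $R'\in(R,R+\epsilon)$, the push-forward of $[\oX_i]$ restricted to $B(p_i,R')$ is given by an integer valued function $g$, with
$$\int|g|\ge\int_{B(p_i,R')}\Jac F\ge(1-o(1))\Vol B(p_i,R).$$
By slicing, (\ref{close}) and Bishop--Gromov, we can choose $R'$ so that $g$ has total variation at most
$$\frac1\epsilon\int_{B(p_i,R+\epsilon)\setminus B(p_i,R)}\|\adj A\|\le\Bigl(\frac{V(R+\epsilon)-V(R)}{\epsilon V(R)}+o(1)\Bigr)\Vol B(p_i,R).$$
Define $R_i$ by $V(R_i)=\Vol\{g\ne0\}$. The ratio $V'/V$ is strictly decreasing. So the isoperimetric inequality in $\HH$, applied to the level sets of $|g|$, bounds the total variation below by $(V'/V)(R_i)\int|g|$. Hence $\liminf R_i$ is at least a number which tends to $R$ as $\epsilon\to0$. As $\{g\neq0\}\subset F(B(p_i,R+\epsilon))$, the compact set $F_\infty(\overline B(p,R))$ has volume at least $V(R)$, and so is all of $\overline B(F_\infty(p),R)$. Apply Lemma \ref{limit}.
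\end{proof}

The second criterion uses only information far from $p_i$. Let $(t,\omega)$ be polar coordinates on $\HH$ about $F(p_i)$. We identify the sphere of directions with $S$, and give it its probability measure $d\omega$. We regard $t$ and $\omega$ also as functions on $\oX_i$, through $F$.

\begin{prop}\label{far}
Let $n\ge4$, $0<\beta\le1/4$ and $0<\kappa\le\beta/(50n)$. Let $s=s_i\to\infty$ and $\lambda_i\to0$. Let $\Sigma_i\subset S$ be the complement of two closed caps of radius $\lambda_i$, with centers $\omega_i^\pm$, and put
$$\cC=\{(t,\omega):\ s/4<t<(1+10\kappa)s,\ \omega\in\Sigma_i\}.$$
Suppose $G:\cC\to\oX_i$ is a continuous section of $F$ whose image $\Omega$ consists of $\delta$-regular points, for a fixed small $\delta$. Put $a=t-d(p_i,\cdot)$ and $a_i(\omega)=a(G(s,\omega))$. Assume
\begin{enumerate}
\item[(i)] $|a|\le\kappa s$ on $\Omega$;
\item[(ii)] $\int_\Omega\hat\rho\le e^{(N-2-\beta)s}$;
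\item[(iii)] $\liminf\int_{\Sigma_i}e^{-|a_i|}\,d\omega>0$.
\end{enumerate}
Then $a_i\to0$ in measure, and the $p_i$ are asymptotically regular.
\end{prop}

\begin{proof}
We pass to subsequences freely. Identify each $F(p_i)$ with a fixed point $y$, normalize $B_\omega(y)=0$, and assume $\omega_i^\pm\to\omega^\pm$. Let $q_i$ be any points at bounded distance from $p_i$. Put $r=d(q_i,\cdot)$, and redefine $a=t-r$ and $a_i$ accordingly. Then $|a|\le2\kappa s$, and (iii) still holds. Below, $\eta,\chi,\psi$ are fixed nonnegative functions in $C_c^\infty(S\setminus\{\omega^\pm\})$, and constants may depend on them. Integrals are over $\Omega$ unless indicated.

The map $F:\Omega\to\cC$ is a homeomorphism. By the area formula, the integral of a function $g$ over $\Omega$ differs from that of $g\circ G$ over $\cC$ by at most $\sup|g|\int\rho$. By (\ref{stokes}), $F$ pushes $\Jac F\,dx$ forward to $\pm dz$ with a constant sign, and for Lipschitz $g$ the function $g\circ G$ has locally bounded variation, with
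\begin{equation}\label{bv}
|D(g\circ G)|\le C\,F_*(|\nabla g|\,dx).
\end{equation}

Call a quantity \emph{negligible} if it is $O(e^{(N-2-\beta/3)s})$. By (ii) and Cauchy--Schwarz, each of
$$\int\hat\rho,\qquad\int\sqrt\rho\,e^{-t},\qquad\Vol(\Omega\cap\{t<s/4+1\})$$
is negligible, even after multiplication by $s^2$. Because of the last of these, we may cut off test functions near $t=s/4$ without further comment.

\medskip
\emph{Step 1: an integral inequality.}
Put $Q=|\nabla t|^2-1$, so that $Q=O(\sqrt\rho)$. From $|\nabla r|=1$, the chain rule and (\ref{close}),
\begin{equation}\label{eik}
2\nabla t\cdot\nabla a=Q+|\nabla a|^2,\qquad\Delta t=(N-Q)\coth t+O(\hat\rho).
\end{equation}
Let $s\le s'\le(1+6\kappa)s$. Let $b(t,r)\ge0$ be a function on the strip $|t-r|\le2\kappa s$ which vanishes for $r\ge s'$, is Lipschitz, is $C^1$ for $r<s'$, and satisfies $b\le Cs$ and $|\nabla b|\le C$. We claim that, up to a negligible error,
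\begin{multline}\label{basic}
\int\Bigl[\tfrac12\eta(b_t-b_r)|\nabla a|^2+b\,\nabla\eta\cdot\nabla a\Bigr]\\
\le N\int\eta b\,(\coth r-\coth t)+C\int_{r<s'}\eta\sqrt\rho\,|\nabla a| .
\end{multline}
Write $\partial=\partial_t+\partial_r$, so that $\nabla b=(\partial b)\nabla t-b_r\nabla a$. Test (\ref{lap}) and the formula for $\Delta t$ with $\eta b$, subtract, and use the first identity in (\ref{eik}). This gives (\ref{basic}), but with $\int\eta(b-\frac12\partial b)Q$ as the last term. That term is only of order $\sqrt\rho$ pointwise, so we need a cancellation.

Let $Y=\nabla t-\adj(A)\,\partial/\partial t$. By (\ref{close}), (\ref{stokes}) and (\ref{eik}),
$$Y=O(\sqrt\rho),\qquad Y\cdot\nabla t=Q+O(\rho),\qquad\dv Y=-Q\coth t+O(\hat\rho).$$
The function
$$\tilde b=\tfrac12b+\tfrac12\int_0^\infty e^{-x}\,b(t+x,r+x)\,dx$$
satisfies the same conditions as $b$, and $\partial\tilde b-\tilde b=\frac12\partial b-b$. Test the formula for $\dv Y$ with $\eta\tilde b$. As $|\nabla\eta|\le Ce^{-t}$, we obtain
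$$\int\eta(\partial\tilde b-\tilde b)Q=\int\eta\,\tilde b_r\,\nabla a\cdot Y+\text{negligible}.$$
This proves (\ref{basic}).

\medskip
\emph{Step 2: energy.}
Take $\eta=\chi^2$ and $b=(s'-r)_+$ in (\ref{basic}), and absorb the terms linear in $|\nabla a|$. What remains on the right is a negligible term plus at most
$$C\int_{r<s'}(1+(s'-r)^2)e^{-2r}+C\int_{t<s'}(s'-t)^2e^{-2t}.$$
Estimate the first integral by Bishop's inequality and the second on $\cC$. Since $N>2$,
\begin{equation}\label{energy}
\int_{r<s'}\chi^2|\nabla a|^2\le Ce^{(N-2)s'} .
\end{equation}
In particular, the last term of (\ref{basic}) is always negligible.

Where $|t-s|\le3\kappa s$ we have $r<(1+6\kappa)s$. So (\ref{bv}), (\ref{energy}) and Cauchy--Schwarz give, for large $i$,
\begin{equation}\label{osc}
\int_S\chi(\omega)\sup_{|t-s|\le3\kappa s}\bigl|a(G(t,\omega))-a_i(\omega)\bigr|\,d\omega\le e^{-s/2}.
\end{equation}

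\medskip
\emph{Step 3: mass.} We claim that
\begin{equation}\label{mass}
\int_S\psi\,e^{Na_i}\,d\omega\le\mu_{q_i}(\psi)+o(1).
\end{equation}
Let $u(x)=\mu_x(\psi)$. At a point of $\Omega$ with coordinates $(t,\omega)$, (\ref{close}) and $\E[\xi]=0$ give
$$\nabla u\cdot\nabla t=-N\,\E\bigl[(\psi(\theta)-\psi(\omega))\,v\cdot\partial/\partial t\bigr]+O(\sqrt\rho).$$
As $t\to\infty$, $v\cdot\partial/\partial t\to1$ uniformly for $\theta$ outside any fixed cap about $\omega$. Hence
$$u=\psi(\omega)+O(|\nabla u|+\sqrt\rho)+o(1)\quad\text{on }\Omega.$$
Choose $w$ in Lemma \ref{mean} supported in $[s-\kappa s,s]$, with $w+|w'|\le C/(\kappa s)$. By that lemma and Cauchy--Schwarz, $\int|\nabla u|\,w(r)/V'(r)\to0$. By (ii), the same holds with $\sqrt\rho$ in place of $|\nabla u|$. Therefore
$$\int\psi(\omega)\,w(r)/V'(r)\le u(q_i)+o(1).$$
Transfer the integral to $\cC$ and use (\ref{osc}). Since $V'(t)/V'(t-a)=(1+o(1))e^{Na}$, we get (\ref{mass}).

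Now fix $K>0$. On the shell $s-1<t<s$, the gradient of $\max\{a,-K\}$ vanishes unless $r<s+K$. By (\ref{bv}), and (\ref{energy}) with $s'=s+K$, the functions
$$\omega\mapsto\int_{s-1}^s\max\{a(G(t,\omega)),-K\}\,dt$$
have locally bounded variation on $S\setminus\{\omega^\pm\}$, uniformly in $i$. Together with (\ref{osc}) and (\ref{mass}), this shows that a subsequence of the $a_i$ converges a.e.\ to some $a_\infty:S\to[-\infty,\infty)$. Put
$$2^*=\frac{2N}{N-2},\qquad\varphi_i=e^{(N-2)a_i/2},\qquad\varphi=e^{(N-2)a_\infty/2}.$$
By (iii) and (\ref{mass}), $0<\|\varphi\|_{2^*}\le1$, and $\varphi_i\to\varphi$ locally in $L^{2^*-1}$ away from $\omega^\pm$.

\medskip
\emph{Step 4: the Yamabe inequality.}
Fix a smooth $b_0\ge0$ supported in $[-1,1]$, not identically zero, and let $b_1(x)=\int_x^\infty b_0$. Apply (\ref{basic}) with $b=b_0(t+r-2s)$, for which $b_t=b_r$. To evaluate the left side, apply (\ref{stokes}) with $g=b_1(t+r-2s)$ and the hyperbolic gradient of $\eta(\omega)$. This vector field is orthogonal to $\partial/\partial t$ and has divergence $\Delta_S\eta/\sinh^2t$. Also $\adj A=A^T+O(\sqrt\rho)$. Up to a negligible error we find
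$$-\int b_1(t+r-2s)\frac{\Delta_S\eta}{\sinh^2t}\le N\int\eta\,b_0(t+r-2s)\,(\coth r-\coth t).$$
Transfer this to $\cC$, and put $t=s+x$. The integrands depend on $a$ only where $|x|\le3\kappa s$, so by (\ref{osc}) we may replace $a$ by $a_i(\omega)$. There $\coth r-\coth t=2e^{-2t}(e^{2a}-1)+O(e^{-3s})$. For some constant $c_0>0$,
$$\int b_0(2x-a_i)e^{(N-2)x}dx=c_0\varphi_i,\qquad\int b_1(2x-a_i)e^{(N-2)x}dx=\frac{2c_0}{N-2}\varphi_i .$$
Divide by $e^{(N-2)s}$ and let $i\to\infty$. The result is
$$-\int_S\varphi\,\Delta_S\eta\le\frac{N(N-2)}4\int_S\eta\,(\varphi^{2^*-1}-\varphi).$$
This extends to all smooth $\eta\ge0$ on $S$. Indeed, since $\varphi\in L^{2^*}$, cutting $\eta$ off on caps of radius $\epsilon$ about $\omega^\pm$ changes the left side by $O(\epsilon^{(N-2)/2})$. Hence
$$\varphi\le\mathcal K(\varphi^{2^*-1}),\qquad\mathcal K=\Bigl(1-\frac4{N(N-2)}\Delta_S\Bigr)^{-1}.$$

Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{Li} states that $\|\mathcal Kg\|_{2^*}\le\|g\|_{2N/(N+2)}$, with equality only if $|g|^{2N/(N+2)}d\omega$ is a multiple of a visual measure. So $\|\varphi\|_{2^*}\le\|\varphi\|_{2^*}^{2^*-1}$. As $0<\|\varphi\|_{2^*}\le1$, equality holds and the norm is $1$. Thus $e^{Na_\infty}d\omega=\nu_{y'}$ for some $y'\in\HH$, that is,
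$$a_\infty(\omega)=-B_\omega(y').$$
By (\ref{mass}), every weak limit of $\mu_{q_i}$ dominates $\nu_{y'}$, and so equals it. Therefore $F(q_i)\to y'$ and $\Ho(q_i)\to0$.

\medskip
\emph{Step 5: conclusion.}
For $q_i=p_i$ we have $y'=y$, so $a_\infty=0$. This is the first assertion. As the $q_i$ were arbitrary, $\Ho\to0$ uniformly at bounded distance from $p_i$.

Let $(\oX_i,p_i)\to(X_\infty,p)$. Apply Step 4 to sequences $q_i\to q$, for $q$ in a countable dense subset of $X_\infty$, and call the resulting point $F_\infty(q)$. For a.e.\ $\omega$ and all these $q$,
$$d(q_i,G(s,\omega))-d(p_i,G(s,\omega))\longrightarrow B_\omega(F_\infty(q)).$$
The left side is $1$-Lipschitz in $q_i$. So $F_\infty$ extends to a $1$-Lipschitz map on $X_\infty$. Any further sequence $q_i$ can be added to the countable family, so $F_i\to F_\infty$ uniformly on bounded sets. The minimum of the left side over $q_i\in\overline B(p_i,R)$ is $-R$. Hence $B_\omega\circ F_\infty$ takes the value $-R$ on $\overline B(p,R)$. The only point of $\overline B(y,R)$ where $B_\omega=-R$ is the point $(R,\omega)$. So $F_\infty$ maps $\overline B(p,R)$ onto $\overline B(y,R)$ for every $R$, and Lemma \ref{limit} applies.
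\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $n\ge3$. Let $\alpha=1$ if $n=3$, and otherwise let $\alpha\ge0$ satisfy
$$\alpha>1-\frac{n-3}{\lceil n/2\rceil}.$$
For each $\delta>0$ there is $\varepsilon=\varepsilon(n,\alpha,\delta)>0$ with the following property. Let $X$ be a compact oriented space, $M$ a closed oriented hyperbolic $n$-manifold, and $f:X\to M$ a map of degree $d\ne0$. If
$$\Vol(X)\le|d|\Vol(M)+\varepsilon\min\{1,\sys M\}^\alpha,$$
then $f$ is homotopic to a covering map $F$ with $|\Jac F|\le1$, whose lift to the universal covers is a $\delta$-isometry on every ball of radius $1/\delta$. If $X$ is a Riemannian manifold, $F$ is a local diffeomorphism.
\end{thm}

\begin{proof}
We may assume $\alpha\le1$. If $\alpha<1$, fix $\beta\in(0,1/4]$ with $k(1-\alpha)\le N-2-2\beta$. It suffices to treat small $\delta$, so we assume that $\kappa=2\delta$ is at most $\beta/(50n)$. Let $\cG\subset\oX$ be the set of $\delta$-regular points. If $\cG=\oX$, then by Theorem \ref{reif} the map $F:\oX\to\HH$ is a covering, hence a homeomorphism, and we are done.

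Suppose instead that there is a sequence with $\cG\ne\oX$ and
$$D\,\min\{1,\sys M\}^{-\alpha}\to0.$$
In particular $D\to0$, and $D\,m^\alpha\le C$ everywhere by Lemma \ref{tube}(a).

\medskip
\emph{Step 1: points of small multiplicity.}
By Fubini's theorem and Bishop--Gromov, the average of $\rho$ over $B(x,R)\subset\oX$, integrated over $x\in X$, is at most $C(R)D$. Since $F$ is onto and $|\Jac F|\le1$, the set $\{m\circ F=1\}$ has volume at least $c$ in $X$. So Proposition \ref{local} shows that, for large $i$, $\cG$ contains a point with $m\circ F=1$.

Next we claim:
\begin{equation}\label{shallow}
\text{if }p_i\in\overline\cG\text{ and }D\,m(F(p_i))\to0,\text{ then the }p_i\text{ are asymptotically regular.}
\end{equation}
By Lemma \ref{tube}(a), at most $Cm(F(p_i))$ elements of $\Gamma$ move $p_i$ by at most $1$. Covering $B(p_i,2R)$ by $C(R)$ balls of radius $1/2$, we see that $B(p_i,R)\to X$ has multiplicity at most $C(R)m(F(p_i))$. So $\int_{B(p_i,R)}\rho\to0$. Also $\Vol B(p_i,r_0)\ge V(r_0/2)$, by Theorem \ref{reif} and $|\Jac F|\le1$. Proposition \ref{local} now gives (\ref{shallow}).

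\medskip
\emph{Step 2: the first irregular point.}
Let $\mathcal A$ be the union of the axes of the tubes. For $z\notin\mathcal A$, let $c_z$ be the segment of outward ray from $z$ to the set $\{m=1\}$, which is a constant path if $m(z)=1$. It depends continuously on $z$. Let $\cV$ be the set of $x\in\cG$ such that $F(x)\notin\mathcal A$ and $c_{F(x)}$ lifts to a path in $\cG$ starting at $x$. This set is open and $\Gamma$-invariant, and it is nonempty by Step 1. Put
$$\cW=\overline\cV,\qquad m_*=\min_{\cW\setminus\cG}m\circ F,\qquad\cW_*=\cW\cap\{m\circ F<m_*\}\subset\cG,$$
with $m_*=\infty$ if $\cW\subset\cG$.

The set $\cW_*$ is open. To see this, take a neighborhood $\mathcal O\subset\cG\cap\{m\circ F<m_*\}$ of a point of $\cW_*$ which $F$ maps homeomorphically onto a ball. Then $\mathcal O\setminus F^{-1}(\mathcal A)$ is connected, is dense in $\mathcal O$, and meets $\cV$. Moreover $\cV$ is relatively closed in it, because a limit of lifts is a lift by Theorem \ref{reif}, and this lift lies in $\cW_*\subset\cG$. So $\mathcal O\subset\cW$.

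Thus $\cW_*$ is open and closed in $\{m\circ F<m_*\}$. By Theorem \ref{reif}, a path in $\{m<m_*\}$ lifts to $\cW_*$ from any lift of its initial point in $\cW_*$. If $m_*=\infty$, then $\cW_*=\oX$, contrary to assumption. So there is $p\in\cW\setminus\cG$ with $m(F(p))=m_*$. By (\ref{shallow}), $Dm_*$ is bounded away from $0$. Hence $m_*\to\infty$ and $\alpha<1$. In particular $n\ge4$.

Taking a limit of lifts starting in $\cV$, we get a path $q(\sigma)$, $\sigma\ge0$, with $q(0)=p$, such that $y(\sigma)=F(q(\sigma))$ follows an outward ray of a tube $\cT$ at unit speed, as far as $\{m=1\}$. For $\sigma>0$ we have $q(\sigma)\in\cW_*$.

\medskip
\emph{Step 3: checking (i) and (ii).}
Let $q=q(\sigma)$ and $y=y(\sigma)$, where $\sigma=\sigma_i$ is any sequence with $m(y)\to\infty$. Define $R$ and $s$ by
$$m(y)=C_1e^{kR},\qquad R=(1+10\kappa)s .$$
Then $B(y,R)\subset\cT$ by Lemma \ref{tube}(b). Use polar coordinates about $y$. The outward direction $\omega_0$ makes an angle at least $\pi/2$ with $\omega^\pm$.

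Fix $\lambda$. By Lemma \ref{tube}(d), $m<m(y)\le m_*$ on the region $\cC_\lambda(y)\cap\{C(\lambda)\le t<R\}$. As $N\ge3$, this region is connected and simply connected. So $F$ has a unique section $G$ over it with values in $\cW_*$ and $G(t,\omega_0)=q(\sigma+t)$. We claim that, for $z=(t,\omega)$ in the region,
\begin{equation}\label{apriori}
(t-C(\lambda))/(1+\delta)\le d(q,G(z))\le(1+\delta)t+C(\lambda).
\end{equation}
For the upper bound, lift the path which follows the outward ray to the inner boundary sphere, moves a distance at most $C(\lambda)$ along that sphere, and then goes radially to $z$.

For the lower bound, let $x'$ be the last point with $m\circ F\ge m(y)$ on a shortest path from $q$ to $G(z)$. The rest of the path lies in $\cW_*\subset\cG$. So it suffices to show that $z'=F(x')$ satisfies $d(z',z)\ge t-C(\lambda)$. If $z'\notin\cT$, then $B(z',R)$ lies in another tube by Lemma \ref{tube}(b), and $d(z',z)\ge R\geq t$. If $z'\in\cT$, apply Lemma \ref{tube}(d) with $\lambda/2$. Either $d(y,z')\le C(\lambda)$, or $z$ and $z'$ subtend an angle at least $\lambda/2$ at $y$. In both cases $d(z',z)\ge t-C(\lambda)$. This proves (\ref{apriori}), which gives (i) for large $i$.

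If $x$ and $\gamma x$ both lie in the image of $G$, then $\gamma\in\Lambda$, and $d(y,\gamma y)\le C(\lambda)$ by Lemma \ref{tube}(c). So this image projects to $X$ with multiplicity at most $C(\lambda)m(y)$. By Proposition \ref{tension}, the integral of $\hat\rho$ over it is at most
$$C(\lambda)\,m(y)\,D\le C(\lambda)\,m(y)^{1-\alpha}\le C(\lambda)\,e^{(N-2-2\beta+10\kappa k)s}.$$
This gives (ii) for large $i$. Letting $\lambda=\lambda_i\to0$ slowly, we obtain hypotheses (i) and (ii) of Proposition \ref{far} at the points $q$.

\medskip
\emph{Step 4: checking (iii).}
Let $\Theta(\sigma)$ be the average of $e^{-|s-d(q,G(s,\omega))|}$ over the cap of radius $\pi/4$ about $\omega_0$, where $q,s,G,\omega_0$ are those attached to $\sigma$. The point $G(s,\omega)$ is the endpoint of the lift of a spherical arc starting at $y(\sigma+s)$. So $\Theta$ is continuous. By Step 3 and Proposition \ref{far}, along any sequence with $m(y(\sigma))\to\infty$ and $\Theta(\sigma)\ge1/2$, we have $\Theta(\sigma)\to1$ and the points $q(\sigma)$ are asymptotically regular.

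By (\ref{shallow}) and a diagonal argument, choose $\sigma^1=\sigma_i^1$ with $m(y(\sigma^1))\to\infty$ so slowly that $F$ is an $o(1)$-isometry on the ball of radius $10s$ about $q(\sigma^1)$. The lifts defining $\Theta(\sigma^1)$ stay in this ball, so $\Theta(\sigma^1)\to1$. For large $i$, $\Theta$ does not take the value $1/2$ on $[0,\sigma^1]$, by the previous paragraph. Hence $\Theta(0)>1/2$, and the points $p=q(0)$ are asymptotically regular. This contradicts $p\notin\cG$.
\end{proof}

\section{Application to Cone Manifolds and Smooth Manifolds}

We state the applications for $n\ge8$. They hold for $3\le n\le7$ with the factor $\min\{1,\sys M\}^\alpha$.

\begin{cor}\label{cone}
Let $n\ge8$ and $\vartheta<2\pi$. Let $X$ be an Alexandrov space with curvature at least $-1$, bilipschitz to $M$, having a point of volume density at most $\vartheta/2\pi$. For example, $X$ may be a cone-manifold with curvature at least $-1$, all cone angles at most $2\pi$, and one cone angle at most $\vartheta$. Then $\Vol(X)\ge\Vol(M)+\varepsilon(n,\vartheta)$.
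\end{cor}
\begin{proof}
Choose $\delta$ with $V(1-\delta)/V(1)>\vartheta/2\pi$. If the conclusion of Theorem \ref{main} held, the image of every unit ball in the universal cover would contain a ball of radius $1-\delta$. Since $|\Jac F|\le1$, Bishop--Gromov would make every density at least $V(1-\delta)/V(1)$.
\end{proof}

\begin{cor}\label{smooth}
Let $n\ge8$, and let $X$ be a closed oriented Riemannian manifold with $\mathrm{Ric}\ge-(n-1)$ and a degree one map to $M$. Either $X$ is diffeomorphic to $M$, or $\Vol(X)\ge\Vol(M)+\varepsilon(n)$.
\end{cor}
\begin{proof}
A smooth covering of degree one is a diffeomorphism.
\end{proof}

This applies, with one constant, to all the exotic smoothings of Farrell--Jones \cite{FJ}. The next proposition shows that the order of the gap is correct for $n\ge8$ and for $n=3$, even under a sectional curvature bound.

\begin{prop}\label{sharp}
\begin{enumerate}
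\item[(a)] Let $P$ be a closed oriented manifold of dimension $n\ge3$. There are closed hyperbolic manifolds $M_j$ with $\Vol(M_j)\to\infty$, and metrics of curvature at least $-1$ on $M_j\#P$, with $\Vol(M_j\#P)-\Vol(M_j)$ bounded.
\item[(b)] For $n=3$ there are degree one maps $X_j\to M_j$, not homotopic to coverings, such that $X_j$ has curvature at least $-1$, $\sys M_j\to0$, and $\Vol(X_j)\le\Vol(M_j)+C\sys M_j$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Take $M$ with an infinite cyclic cover $M_\infty$ \cite{Mi}, and a smooth function $h$ on $M_\infty$ which increases by $1$ under the generating deck transformation. Let $M_j$ be the corresponding $j$-fold cover of $M$. Form the connected sum inside a fixed small ball, with a fixed metric $g$ and a fixed extension of $h$ on the inserted piece. Put
$$u=L\sum_{l\in\mathbb Z}\exp\bigl(-\epsilon\sqrt{1+(h-jl)^2}\bigr).$$
For $\epsilon\le1$ we have $|du|+|\nabla^2u|\le C\epsilon u$, with $C$ independent of $j$ and $L$. Fix $\epsilon$ small. Wherever $g$ has curvature at least $-K$, the metric $e^{2u}g$ has curvature at least $-e^{-2u}(K+u+u^2)$. This is at least $-1$ when $K=1$, and also on the inserted piece if $L$ is large. Both $\sup u$ and $\int u$ are bounded independently of $j$, so the added volume is bounded.

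(b) Let $M_j$ be a sequence of distinct hyperbolic Dehn fillings of a one-cusped manifold $Z$. For large $j$ the core of the filling is the shortest geodesic, and $\Vol(Z)-\Vol(M_j)\sim\frac\pi2\sys M_j$ \cite{NZ}. Let $X_j$ be obtained by gluing a trefoil exterior to $Z$, with the longitude glued to the filling slope. Pinching the exterior to a solid torus gives a degree one map $X_j\to M_j$. It is not homotopic to a covering, since $\pi_1(X_j)$ contains $\mathbb Z^2$.

Give the exterior its $\mathbb H^2\times\mathbb R$ geometry with very short fibers. Far out in the two cusps, slowly bend the warping functions to constants, keeping the curvature at least $-1-\epsilon$. Join the two flat tori by a slowly varying family of flat metrics. Shrinking both tori by the same factor does not change the length needed for this. So the total volume can be made less than $\Vol(Z)+\epsilon$. Rescale, and take $\epsilon$ much smaller than $\sys M_j$.
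\end{proof}

\section{Concluding Remarks}\label{conclusion}

\noindent\textbf{1.} The statement one would like is Theorem \ref{main} with $\alpha=0$ for all $n\ge4$. We have not proved this for $4\le n\le7$. For $n=6,7$ we have $\lceil n/2\rceil=n-3$. Our proof then just fails, because (\ref{apriori}) loses a factor $e^{C\delta s}$.

\smallskip
\noindent\textbf{2.} For $n=4,5$, a uniform gap would have a consequence for hyperbolic manifolds themselves. Suppose a closed geodesic of $M$ has an embedded tubular neighborhood of large radius $R$, with metric $dr^2+\cosh^2r\,dx^2+\sinh^2r\,g_{S^{n-2}}$. Replace $\cosh r$ and $\sinh r$ by $\frac12\cosh(r+\log2)$ and $\frac12\sinh(r+\log2)$, for $r\ge-\log2$. The new metric has curvature at least $-1$ and density $2^{2-n}$ along the core, and it differs from the old one by $O(e^{-2r})$. Interpolating near $r=R$ and rescaling gives an Alexandrov space whose volume exceeds $\Vol(M)$ by $O(e^{-2R}\Vol(M))$. So Corollary \ref{cone} in a dimension $n\ge4$ implies $\Vol(M)\ge c\,e^{2R}$. Counting as in Lemma \ref{tube}(b) gives only $\Vol(M)\ge c\,e^{(n-1-k)R}$, and $n-1-k=1$ for $n=4,5$. We do not know whether the stronger bound holds in these two dimensions.

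\smallskip
\noindent\textbf{3.} The proof uses compactness, and gives no numerical value for $\varepsilon$.

\appendix
\section{Proof of Lemma \ref{tube}}

(a) Cover $\overline B(z,L)$ by $C(L)$ balls of radius $\varepsilon_0/4$. Each contains at most $2m(z)$ orbit points. For the second assertion, the elements contributing to $m(z)$ are powers of a single element, with translation length less than $\varepsilon_0$.

(b) This is a pigeonhole argument of a familiar kind; compare \cite{BCD}. Since $m(y)>1$, the point $y$ lies in a tube, with group $\Lambda$. In the hyperboloid model take coordinates $z_\pm>0$ and $z'\in\mathbb R^{n-1}$ with $z_+z_-=1+|z'|^2$, in which the axis is $z'=0$. An element $\gamma\in\Lambda$ multiplies $z_\pm$ by $e^{\pm\ell}$. It rotates the components $z_1,\dots,z_{k-1}$ of $z'$ in $k-1$ fixed orthogonal planes by angles $\theta_j\in[-\pi,\pi]$, and fixes the remaining direction if there is one. Then
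$$\cosh d(z,\gamma z)-1=z_+z_-(\cosh\ell-1)+\sum_j|z_j|^2(1-\cos\theta_j).$$
At least $m(y)$ elements move $y$ by less than $\varepsilon_0$. For each of them, the $k$ numbers $\ell\sqrt{y_+y_-}$ and $\theta_j(1+|y_j|)$ are bounded by $C$. Given a small $c>0$, if $C_1$ is large then two of these elements agree in all $k$ numbers to within $ce^{-R}$. On $B(y,R)$, the functions $\sqrt{z_+z_-}$ and $1+|z_j|$ are at most $Ce^R$ times their values at $y$. So the quotient of the two elements moves every point of $B(y,R)$ by less than $\varepsilon_0$.

(c) In polar coordinates about $y$, the ratios $z_\pm/y_\pm$ are $\cosh t-\sinh t\cos\angle(\omega,\omega^\pm)$, for a suitable labelling of $\omega^\pm$. On $\cC_\lambda(y)$ both lie between $c(\lambda)e^t$ and $e^t$. Since $z_+z_-$ is $\Lambda$-invariant, it follows that
\begin{equation}\label{level}
|d(y,\gamma z)-d(y,z)|\le C(\lambda),\qquad|\ell|\le C(\lambda).
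\end{equation}
Use the upper half-space model with height function $y_+/z_+$. Up to factors $C(\lambda)$, the points $y$ and $\gamma^{-1}y$ have height $1$, the point $z$ has height $e^{-t}$, and the hyperbolic cosine of its distance to each of them is $e^t$. By the distance formula, both points are within Euclidean distance $C(\lambda)$ of $z$. Hence $d(y,\gamma^{-1}y)\le C(\lambda)$.

(d) Let $t=d(y,z)$ and $E=\{\gamma\in\Lambda:d(z,\gamma z)<\varepsilon_0\}$, so that $|E|\ge m(z)$. Apply elements of $E$ to $z$ one after another. As $\Lambda$ is abelian, each step has length less than $\varepsilon_0$. While the point remains in $\cC_{\lambda/2}(y)$, its distance from $y$ is at least $t-C(\lambda)$ by (\ref{level}), so the next step changes its direction by at most $C(\lambda)e^{-t}$. It therefore remains in $\cC_{\lambda/2}(y)$ for $J=\lfloor c(\lambda)e^t\rfloor$ steps. By (c), every product of $J$ elements of $E$ moves $y$ by at most $C(\lambda)$. Since $\Lambda\cong\mathbb Z$, there are at least $J(|E|-1)$ such products. By (a), $J(m(z)-1)\le C(\lambda)m(y)$. For $t\ge C(\lambda)$ this gives $m(z)\le1+m(y)/4<m(y)$. \qed

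\end{document}
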